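# Fully Dynamic Triconnectivity and $k$-Connectivity in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every constant $k$, we give a deterministic data structure that maintains an arbitrary undirected graph under edge insertions and deletions and answers $k$-vertex-connectivity and $k$-edge-connectivity queries. Every operation takes polylogarithmic amortized time. The structure handles pairwise and global connectivity, and it returns a minimum cut whenever the connectivity is below the threshold. For triconnectivity, the best previous update time was linear. For 3-edge-connectivity it was $n^{o(1)}$. The only nontrivial data structure we use is ordinary dynamic connectivity.

## 1. Introduction

For distinct vertices $s,t$ of a graph $G$, let $\kappa(s,t)$ be the maximum number of internally vertex-disjoint $s$–$t$ paths. Let $\lambda(s,t)$ be the maximum number of edge-disjoint ones. Write $\kappa(G)$ and $\lambda(G)$ for the minima over all pairs. An $s$–$t$ vertex cut consists of vertices other than $s$ and $t$, together with the edge $st$ if it exists.

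### Previous results

Holm, de Lichtenberg and Thorup [10] gave deterministic fully dynamic algorithms with polylogarithmic amortized time for connectivity, 2-edge-connectivity and biconnectivity. See [11, 18] for recent improvements. For higher connectivity in general graphs, the best fully dynamic bounds we know of are the following.

| Problem | Previous update time |
|---|---|
| 3-vertex-connectivity | $O(n)$ [7] |
| 4-vertex-connectivity | $O(n\,\alpha(n))$ [7] |
| $k$-vertex-connectivity, constant $k\ge5$ | no sublinear bound |
| $k$-edge-connectivity, constant $k\ge3$ | $n^{o(1)}$, pairwise [14] and global [15, 6] |

Faster triconnectivity algorithms are known in restricted settings:

- **Insertions only.** Di Battista and Tamassia [5] gave amortized bounds using SPQR-trees. Holm and Rotenberg [12] obtained $O(\log^3n)$ worst-case time, which Christiansen and Rotenberg [4] improved to $O(\log^2 n)$. See [1] for incremental global vertex connectivity.
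- **Planar graphs.** The update time is $O(\sqrt n)$ [8], and polylogarithmic if there are no insertions [9].
- **Offline.** The time is $O(\log n)$ if all operations are known in advance [20].

Fully dynamic triconnectivity in polylogarithmic time was still recorded as open in October 2026 [4].

### Our result

We solve this problem, together with its analogues for every constant vertex or edge connectivity.

**Theorem 1.** *Let $1\le k\le n-2$. There is a deterministic data structure for a simple undirected $n$-vertex graph $G$ that supports edge insertions, edge deletions and the following queries.*

1. *Given $s\ne t$, return $\min\{\kappa(s,t),k+1\}$ and $\min\{\lambda(s,t),k+1\}$.*
2. *Return $\min\{\kappa(G),k+1\}$ and $\min\{\lambda(G),k+1\}$.*
3. *Given a set $F$ of at most $k$ vertices and $s,t\notin F$, decide whether $s$ and $t$ are connected in $G-F$.*

*In (1) and (2), each value that is at most $k$ comes with a minimum cut. If $G$ initially has $m$ edges, then initialization and any $T$ online operations take total time*
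$$(n+m+T)\cdot(2^k\log n)^{O(k)}.$$

Triconnectivity is the case $k=2$. The amortized time is polylogarithmic for constant $k$, and it is $n^{o(1)}$ for $k=o(\sqrt{\log n})$. Even connectivity requires $\Omega(\log n)$ time per operation [19]. Our bounds are amortized, so they do not subsume the worst-case guarantees of [12, 14, 15, 18].

### Approach

We maintain hypergraphs $H_0,H_1,\dots,H_\ell$ with geometrically decreasing size bounds. Here $H_0$ represents $G$, and $H_{i+1}$ preserves the small cuts of $H_i$ among the vertices it retains. Smaller levels are rebuilt more often. The usual obstacle in such hierarchies [14, 18] is that one change at a level causes several changes at the next, and these factors multiply.

We avoid bounding this factor. Apart from the actual graph updates, a level changes only by *refinement*: a hyperedge gains a new vertex, or it is divided in two. We show that the next level can absorb *any number* of refinements while staying half as large. The total length of its own changes is also bounded in terms of size alone.

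To achieve this we must find all relevant small separators as they appear. Separators with a small side are found by local search. For those with two large sides, it suffices to find some sparse cut instead. Lemma 5 shows that one appears as a connected component after deleting one of polylogarithmically many *fixed* vertex sets, so ordinary dynamic connectivity detects it.

Several ingredients have precedents. Splitting along violating cuts with a potential function follows Chalermsook et al. [2]. The vertex version is a truncated form of the well-linked edge sets used by Korhonen [17]. Exposing cuts with a fixed set family is related to randomized contractions [3] and hit-and-miss hashing [16]. Refining a dynamic decomposition only along sparse cuts appears in [13].

### The core statement

For vertex sets $I,J$ of a graph, an *$(I,J)$-separator* is a vertex set that meets every path from $I$ to $J$. It may intersect $I\cup J$. Let $\mu(I,J)$ be the minimum size of such a set. Section 7 derives Theorem 1 from the following statement.

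**Theorem 2.** *There is a deterministic data structure for a simple graph with vertices in $[N]=\{1,\dots,N\}$ that supports adding an isolated vertex, inserting an edge, deleting an edge and the following query. Given $I,J$ of size at most $k+1$, return $\min\{\mu(I,J),k+1\}$, together with a minimum separator if $\mu(I,J)\le k$. Starting from $n_0$ vertices and $m_0$ edges, $T$ operations take total time $(n_0+m_0+T)(2^k\log N)^{O(k)}$.*

We work on a word RAM and use balanced search trees for all dictionaries and priority queues. Logarithms are binary and $N\ge2$. The symbol $\Lambda$ denotes a quantity bounded by $(2^k\log N)^{O(k)}$. We use the following result.

**Dynamic connectivity [10].** *In an initially edgeless graph on $M$ nodes, edge insertions, edge deletions and connectivity queries can be supported deterministically in $O(\log^2M)$ amortized time.*

## 2. Quotients that preserve small separators

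A *hypergraph* $H$ is a finite collection of subsets of $[N]$, called hyperedges. Hyperedges may be empty or repeated. For $X\subseteq H$, let $V(X)$ be the union of its hyperedges, let $\deg_X(v)$ be the number of them that contain $v$, and put
$$\operatorname{vol}(X)=\sum_{e\in X}(1+|e|).$$
For a vertex set $S$, the *$S$-pieces* of $X$ are the classes of the equivalence relation on $X$ generated by "share a vertex outside $S$".

For $I,J\subseteq V(H)$, an *$(I,J)$-separation* is a partition $(L,S,R)$ of $V(H)$ into possibly empty sets such that $I\subseteq L\cup S$, $J\subseteq R\cup S$, and no hyperedge meets both $L$ and $R$. We call $S$ an $(I,J)$-separator and write $\mu_H(I,J)$ for the minimum size of one. For graphs this agrees with the earlier definition.

A *decomposition* of $H$ consists of a partition of its hyperedges into nonempty *parts* and a set $Z\subseteq V(H)$ of *pinned* vertices. Every vertex that occurs in more than one part must be pinned. For a part $A$, put $b(A)=|V(A)\cap Z|$. The *quotient* $H'$ has one hyperedge $V(A)\cap Z$ for each part $A$. Thus $V(H')=Z$.

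For a subset $X$ of a part $A$, its *interface* is
$$\sigma(X)=V(X)\cap V(A\setminus X).$$
If $X$ is a union of $S$-pieces of $A$, then $\sigma(X)\subseteq S$. Conversely, $X$ and $A\setminus X$ are always unions of $\sigma(X)$-pieces of $A$.

Call $X$ a **violation** if $|\sigma(X)|\le k$ and each of the two sets
$$V(X)\setminus\sigma(X),\qquad V(A\setminus X)\setminus\sigma(X)$$
contains more than $|\sigma(X)\setminus Z|$ pinned vertices.

**Lemma 3.** *Let $I,J\subseteq Z$. Every $(I,J)$-separator of $H'$ is an $(I,J)$-separator of $H$. If no part has a violation, then*
$$\min\{\mu_H(I,J),k+1\}=\min\{\mu_{H'}(I,J),k+1\}.$$

*Proof.* Let $(L',S,R')$ be an $(I,J)$-separation of $H'$. Each unpinned vertex lies in exactly one part $A$. Put it on the left if $V(A)$ meets $L'$, and on the right otherwise. No part meets both sides, so this is an $(I,J)$-separation of $H$.

Now let $(L,S,R)$ be an $(I,J)$-separation of $H$ with $|S|\le k$. For a part $A$, let $X$ consist of its hyperedges that meet $L$. Then $\sigma(X)\subseteq S$, and
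$$V(A)\cap L\subseteq V(X)\setminus\sigma(X),\qquad V(A)\cap R\subseteq V(A\setminus X)\setminus\sigma(X).$$
Since $X$ is not a violation, one of the sets $V(A)\cap Z\cap L$ and $V(A)\cap Z\cap R$ has size at most $|V(A)\cap(S\setminus Z)|$. Call that set $W_A$, and put
$$S'=(S\cap Z)\cup\bigcup_A W_A.$$
Each vertex of $S\setminus Z$ lies in only one part, so $|S'|\le|S|$. By the choice of the sets $W_A$, the triple $((L\cap Z)\setminus S',\,S',\,(R\cap Z)\setminus S')$ is an $(I,J)$-separation of $H'$. ∎

## 3. Two tests that exclude all violations

Fix an integer $r\ge1$, to be chosen in Section 4, and put
$$q=(k+2)r,\qquad K=(k+1)q.$$

### Sparse pieces

**Lemma 4.** *For integers $j,d\ge1$ there is an explicit family $\mathcal D(j,d)$ of $(2jd\log N)^{O(j)}$ subsets of $[N]$ with the following property. For every $S\subseteq[N]$ with $|S|\le j$ and every nonnegative weight function $w$ on $[N]\setminus S$, some $D\in\mathcal D(j,d)$ satisfies*
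$$S\subseteq D\qquad\text{and}\qquad w(D\setminus S)\le w([N]\setminus S)/d.$$

*Proof.* Let $h=jd\lceil\log N\rceil$. For each of the first $h$ primes $\pi$ and each set of at most $j$ residues modulo $\pi$, include the set of all $v\in[N]$ with one of these residues. The $h$-th prime is $O(h^2)$, which gives the size bound.

Given $S$, let $D_\pi$ be the set defined by the residues of $S$ modulo $\pi$. A vertex $v\notin S$ lies in $D_\pi$ only if $\pi$ divides $v-s$ for some $s\in S$. This happens for at most $j\log N\le h/d$ primes. Averaging over the $h$ primes proves the claim. ∎

Let $\mathcal D=\mathcal D(k,q)$. For $D\in\mathcal D$, call a $D$-piece $C$ of a part $A$ **sparse** if
$$1+|V(C)\cap D|\le\operatorname{vol}(C)/r \tag{1}$$
and $\operatorname{vol}(C)\le\operatorname{vol}(A)/2$.

**Lemma 5.** *Suppose $A$ has no sparse piece. Then for every $S$ with $|S|\le k$, at most one $S$-piece of $A$ has volume at least $q$.*

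*Proof.* Otherwise there is an $S$-piece $U$ with $q\le\operatorname{vol}(U)\le\operatorname{vol}(A)/2$. Lemma 4, applied with $w(v)=\deg_U(v)$, gives $D\in\mathcal D$ with $S\subseteq D$ and
$$\sum_{v\in D\setminus S}\deg_U(v)\le\operatorname{vol}(U)/q.$$
Since $S\subseteq D$, the set $U$ is a disjoint union of $D$-pieces $C_1,\dots,C_p$ of $A$. Each has volume at most $\operatorname{vol}(A)/2$, so it suffices to show that one of them satisfies (1).

Suppose some $V(C_i)$ misses $D\setminus S$. Then $C_i$ is an entire $S$-piece, so $C_i=U$. It satisfies (1), because $1+|V(U)\cap D|\le k+1\le q/r$.

Otherwise every $V(C_i)$ meets $D\setminus S$, and so
$$1+|V(C_i)\cap D|\le(k+2)\,|V(C_i)\cap(D\setminus S)|.$$
Summing over $i$ gives
$$\sum_i\bigl(1+|V(C_i)\cap D|\bigr)\le(k+2)\sum_{v\in D\setminus S}\deg_U(v)\le\frac{\operatorname{vol}(U)}r=\sum_i\frac{\operatorname{vol}(C_i)}r.$$
Hence some $C_i$ satisfies (1). ∎

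The same family $\mathcal D$ works for every $A$. This matters because our parts will themselves be determined by $\mathcal D$.

### Pockets

A subset $X$ of a part $A$ is a **pocket** if the following hold.

- **(P1)** $\operatorname{vol}(X)\le K$.
- **(P2)** For some $S\supseteq\sigma(X)$ with $|S|\le k$, the set $X$ has at most $k+1$ $S$-pieces and exactly one $(S\cap Z)$-piece.
- **(P3)** $V(X)\setminus\sigma(X)$ contains more than $|\sigma(X)\setminus Z|$ pinned vertices.

Define
$$\operatorname{key}(X)=|V(X)\cap Z|+|\sigma(X)\setminus Z|.$$
The set $V(A\setminus X)\setminus\sigma(X)$ equals $V(A)\setminus V(X)$, which contains $b(A)-|V(X)\cap Z|$ pinned vertices. Hence a pocket is a violation exactly when $\operatorname{key}(X)<b(A)$.

**Lemma 6.** *If $A$ has a violation but no sparse piece, then some pocket of $A$ is a violation.*

*Proof.* Let $X$ be a violation, and put $S=\sigma(X)$ and $a=|S\setminus Z|$. The complement $A\setminus X$ is also a violation. By Lemma 5 we may therefore assume that every $S$-piece in $X$ has volume less than $q$.

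Choose $a+1\le k+1$ pinned vertices of $V(X)\setminus S$. Each lies in exactly one $S$-piece. Let $Y\subseteq X$ be the union of these pieces, and let $Y_1,\dots,Y_p$ be the $(S\cap Z)$-pieces of $Y$. Each $Y_i$ is a union of at most $k+1$ $S$-pieces of $A$, each of volume less than $q$. Thus each $Y_i$ satisfies (P1) and (P2).

Each of the $a+1$ chosen vertices lies in exactly one set $V(Y_i)$, and each of the $a$ vertices of $S\setminus Z$ lies in at most one. So some $V(Y_i)$ contains more chosen vertices than vertices of $S\setminus Z$. Since $\sigma(Y_i)\subseteq S\cap V(Y_i)$, this $Y_i$ satisfies (P3).

Finally, $V(A)\setminus V(Y_i)$ contains $V(A)\setminus V(X)$, which has more than $a\ge|\sigma(Y_i)\setminus Z|$ pinned vertices. Hence $Y_i$ is a violation. ∎

**Lemma 7.** *Suppose every unpinned vertex has degree at most $q+1$. Then each hyperedge $e$ lies in at most $K^{O(k)}$ pockets. Given the incidence lists of its part, these pockets can be listed with $K^{O(k)}$ dictionary operations.*

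*Proof.* Run the following branching procedure from $X=\{e\}$ and $S=\emptyset$. Abandon a branch as soon as $\operatorname{vol}(X)$ would exceed $K$.

1. While $V(X)$ has an unprocessed vertex, process the least one by branching on two options. Either put it in $S$, provided $|S|<k$, or add to $X$ all hyperedges of the part that contain it.
2. When all vertices are processed, report $X$ if (P1)–(P3) hold with this $S$.
3. If fewer than $k$ *jumps* have been made, branch on a jump. A jump chooses an unpinned vertex of $S$, adds to $X$ one further hyperedge containing it, and returns to step 1.

A branch processes at most $K$ vertices and puts at most $k$ of them in $S$. It makes at most $k$ jumps, each with at most $k(q+1)$ choices. So there are $K^{O(k)}$ branches, each costing $K^{O(1)}$ operations.

Let $X^*\ni e$ be a pocket, with witness $S^*$ in (P2). Follow the branch that puts a vertex in $S$ exactly when it belongs to $S^*$. Since $\sigma(X^*)\subseteq S^*$, step 1 stays inside $X^*$, and it completes one $S^*$-piece.

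If $X\ne X^*$ at that point, (P2) gives a hyperedge of $X^*\setminus X$ that shares with $X$ a vertex outside $S^*\cap Z$. Since $X$ is a union of $S^*$-pieces, this vertex lies in $S^*\setminus Z$. A jump to that hyperedge is therefore available. After at most $k$ jumps we reach $X=X^*$ and $S=S^*\cap V(X^*)$, which is also a witness. ∎

## 4. The reducer

A *reducer* maintains a decomposition of a changing hypergraph $H$. It accepts two kinds of **free updates**:

- $\mathrm{Reveal}(e,v)$ adds to $e$ a vertex $v\notin V(H)$. Its *length* is $1$.
- $\mathrm{Divide}(e,f,W)$, where $W\subseteq f\subseteq e$, creates the hyperedge $f$ and replaces $e$ by $(e\setminus f)\cup W$. Its *length* is $1+|f|$.

It also accepts four kinds of **paid operations**:

- $\mathrm{Pin}(v)$ pins a vertex $v\in V(H)$.
- $\mathrm{Isolate}(e)$, where $|e|\le2$, pins the vertices of $e$ and makes $\{e\}$ a part.
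- $\mathrm{Insert}(e)$, where $|e|\le2$ and $e\subseteq Z$, adds the hyperedge $e$ as a new part.
- $\mathrm{Delete}(e)$ removes $e$. It requires that $|e|\le2$, that $e\subseteq Z$, that $\{e\}$ is a part, and that each vertex of $e$ lies in another hyperedge.

The *mass* of a changing hypergraph is its current volume plus the volume of all hyperedges deleted so far. Mass never decreases. Put $c=2^{2k+1}$.

**Proposition 8.** *Let $M\ge16$ be an integer with $\log M=O(k+\log N)$. Suppose a reducer starts on $H$ and receives, online, free updates of total length $u$ and $p$ paid operations. Suppose the mass of $H$ stays at most $M$. Then it can deterministically maintain a decomposition with no violation. It reports the changes of the quotient $H'$ as free updates, plus one Insert or Delete for each Insert or Delete it receives. Moreover:*

1. *The mass of $H'$ is at most $M/4+8cp$.*
2. *The reported free updates have total length at most $M\Lambda$.*
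3. *The total time, including initialization, is at most $(M+u+p)\Lambda$.*

The bounds in (1) and (2) do not depend on $u$. We prove them here and prove (3) in Section 5.

### The algorithm

Set $r=16c\lceil\log M\rceil$, with $q$, $K$ and $\mathcal D$ as in Section 3. Then $|\mathcal D|$ and $K^{O(k)}$ are at most $\Lambda$.

To *cut* a part $A$ along a nonempty proper subset $X$, pin $\sigma(X)$ and replace $A$ by the two parts $X$ and $A\setminus X$. Vertices are never unpinned and parts are never merged.

Start with all hyperedges in one part and $Z=\emptyset$. After a free update, the affected hyperedges stay in the original part. Carry out paid operations as specified; Isolate uses at most two pins and one cut. At the start, and after every update or operation, do the following.

1. Pin every vertex of degree greater than $q$.
2. While some part has a sparse piece or a violating pocket, cut the part along that set.

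Each cut increases the number of parts, so the loop terminates. By Lemma 6, no violation remains.

A free update does not itself change any set $V(A)\cap Z$. Pinning an unpinned vertex changes $H'$ by one Reveal, since that vertex lies in only one part. Once $\sigma(X)$ is pinned, cutting along $X$ changes $H'$ by one Divide with $f=V(X)\cap Z$ and $W=\sigma(X)$. Its length is at most $\operatorname{vol}(X)$. An Insert or Delete changes $H'$ by the same operation. So the changes have the claimed form.

### The size of the quotient

We use the standard smaller-half argument in a form that allows growth.

**Lemma 9.** *Consider an evolving partition of the hyperedges of $H$. Suppose free updates keep the affected hyperedges in their class, every inserted or deleted hyperedge forms a class by itself, and the only other changes split one class in two. If the mass is at most $M$, then the sum over all splits of the smaller of the two volumes is at most $M\log M$.*

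*Proof.* Keep deleted hyperedges as frozen classes. The splits form a binary forest. The final volumes of its leaves are positive integers with sum at most $M$. Replace the volume of each class by the total final volume of its descendant leaves. This can only increase the sum in question. Each unit of final volume now lies on the smaller side of at most $\log M$ splits. ∎

Define
$$\Phi(b)=\begin{cases}2^b,&0\le b\le2k+1,\\ c\,(b-2k),&b\ge2k+1.\end{cases}$$
For $b\ge1$ we have $\Phi(b)-\Phi(b-1)=\min\{2^{b-1},c\}$. So $\Phi$ is increasing and convex, its increments are at most $c$, and $\Phi(b)\ge1+b$.

Let $\Psi=\sum_A\Phi(b(A))$, where deleted parts remain in the sum. Then the mass of $H'$ is at most $\Psi$.

**Lemma 10.** *Pinning a vertex increases $\Psi$ by at most $c$. Cutting along $X$, including the pins this requires, increases $\Psi$ by at most $1+2c|\sigma(X)|$. If $X$ is a violation, the cut does not increase $\Psi$.*

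*Proof.* A new pin increases exactly one value $b(A)$, by one. This proves the first claim.

For a cut, let $Z$ and $b=b(A)$ refer to the state before the cut. Put $\sigma=\sigma(X)$, and let $b_1\le b_2$ be the values of the two new parts. Then
$$b_1+b_2=b+|\sigma\cap Z|+2|\sigma\setminus Z|\le b+2|\sigma|.$$
By convexity,
$$\Phi(b_1)+\Phi(b_2)\le\Phi(0)+\Phi(b_1+b_2)\le\Phi(b)+1+2c|\sigma|.$$

Now suppose $X$ is a violation. Compared with $A$, each new part gains $|\sigma\setminus Z|$ pinned vertices and loses more than that. Thus $b_2\le b-1$. Also $b_1+b_2\le b+2k$. There are two cases.

- If $b_1\ge2k+1$, then $\Phi(b_1)+\Phi(b_2)=c(b_1+b_2-4k)\le c(b-2k)=\Phi(b)$.
- If $b_1\le2k$, then $\Phi(b_1)=2^{b_1}\le\min\{2^{b-1},c\}=\Phi(b)-\Phi(b-1)$, and $\Phi(b_2)\le\Phi(b-1)$.

In both cases $\Psi$ does not increase. ∎

*Proof of Proposition 8(1).* Initially $\Psi\le1\le M/16$. We bound its increases by cause.

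- **High-degree pins.** If deleted hyperedges are counted, degrees never decrease and their sum is at most $M$. So there are at most $M/q$ such pins. They contribute at most $cM/q\le M/16$.
- **Sparse pieces.** A $D$-piece $C$ has $\sigma(C)\subseteq V(C)\cap D$. By (1) and Lemma 10, cutting along a sparse piece $C$ contributes at most $2c\operatorname{vol}(C)/r$. Since $C$ is the smaller side, Lemma 9 bounds the total by $2cM\log M/r\le M/8$.
- **Violating pockets.** These contribute nothing.
- **Paid operations.** Pin contributes at most $c$, Isolate at most $6c+1$, Insert at most $4$, and Delete nothing.

Altogether $\Psi\le M/4+8cp$. ∎

*Proof of Proposition 8(2).* There are at most $M$ new pins and at most $M$ cuts. The sparse pieces that are cut have total volume at most $M\log M$. Every other set along which we cut has volume at most $K$. Hence
$$\sum_{\text{cuts along }X}\operatorname{vol}(X)\le M\log M+MK=O(MK).\tag{2}$$
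The reported free updates therefore have total length $O(MK)$. ∎

## 5. Implementing the reducer

This section proves Proposition 8(3).

For each hyperedge, store its vertex set, its size and its part. For each part $A$, store $\operatorname{vol}(A)$ and $b(A)$. For each $v\in V(A)$, keep a *copy* $(v,A)$ that stores $\deg_A(v)$ and the hyperedges of $A$ containing $v$. Make the initial high-degree pins before building the structures below.

The rest of the execution is a sequence of *steps*, each with a length:

- a free update, with its given length;
- a pin, an Insert or a Delete, with length $1$;
- a move of a set $X$ into a new part after $\sigma(X)$ has been pinned, with length $\operatorname{vol}(X)$.

By (2), the total length of all steps is $O(u+p+MK)$.

The basic records need $O(1)$ dictionary operations per unit of length. In particular, we find $\sigma(X)$ by comparing $\deg_X(v)$ with $\deg_A(v)$ for $v\in V(X)$. A step increases any degree by at most one, and only at vertices listed in that step. So high-degree vertices are detected as they arise, and unpinned vertices always have degree at most $q+1$.

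### Maintaining sparse pieces

For each $D\in\mathcal D$, maintain a bipartite incidence graph $\Gamma_D$ in a dynamic connectivity structure. Its nodes are the hyperedges and the copies $(v,A)$ with $v\notin D$. It needs $O(M)$ nodes over the whole execution. Its components correspond to the $D$-pieces of the parts.

For each component $C$, keep a record containing $\operatorname{vol}(C)$ and a dictionary of the nonzero values $\deg_C(v)$ for $v\in D$. Each hyperedge points to its record. The record determines whether (1) holds.

For each part and each $D$, keep the pieces that satisfy (1) in a priority queue ordered by volume. The minimum tells us whether the part has a sparse $D$-piece. If it does, a graph search lists that piece in time proportional to its volume.

A pin does not affect these structures. Reveal, Insert and Delete each need $O(1)$ operations on them. The remaining steps consist of *node splits*, in which a new node $x'$ takes over or duplicates some listed edges of a node $x$.

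- A Divide is one node split, applied to a hyperedge. We first add the extra volume and the duplicated incidences to its component's record.
- A move of $X$ splits the copy of each vertex in $\sigma(X)\setminus D$, one at a time. Afterwards every component of the old part lies in $X$ or in $A\setminus X$. We transfer those in $X$ to the new part.

In both cases, the number of edge updates is at most proportional to the length of the step.

A node split breaks one component into at most two, namely those of $x$ and $x'$. One connectivity query decides whether they differ. If they do, search from $x$ and $x'$ in alternating steps until one search finishes. Each search reads all vertices of every hyperedge it visits, so its cost is proportional to the volume of its component. Build a new record for the finished side and subtract its contents from the old record. The number of dictionary operations is proportional to the smaller of the two volumes.

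The components of $\Gamma_D$ induce a partition of the hyperedges that satisfies the hypotheses of Lemma 9. Hence these searches cost $O(M\log M)$ operations in total for each $D$. Summing over $\mathcal D$, all the work in this subsection takes time $(M+u+p)\Lambda$.

### Maintaining pockets

For each part, store all its pockets in a priority queue ordered by key. Each hyperedge has a list of the pockets that contain it. Comparing the minimum key with $b(A)$ finds a violating pocket if one exists. By Lemma 7, initialization takes time $M\Lambda$.

After a step in a part $A$, call a hyperedge *touched* if at least one of the following holds:

- the step created, deleted, changed or moved it;
- it contains a vertex newly pinned by the step;
- it remains in $A$ and contains a vertex whose degree in $A$ changed and is now at most $K+1$.

A newly pinned vertex has degree at most $q+1$. So there are $O(K)$ touched hyperedges per unit of length, and they can be listed from the copies. Discard all stored pockets that contain a touched hyperedge. Then apply Lemma 7 to every touched hyperedge that still exists, and store each pocket found once. This costs $\Lambda$ per unit of length.

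To check correctness, let $X$ contain no touched hyperedge. We may take $S\subseteq V(X)$ in (P2). Hence the key of $X$, and whether $X$ is a pocket, depend only on its hyperedges, on $V(X)\cap Z$, and on $\sigma(X)$. The first two are unchanged.

If $\operatorname{vol}(X)>K$, then $X$ is not a pocket before or after the step. Otherwise, note that a vertex $v\in V(X)$ lies in $\sigma(X)$ exactly when its degree in the part exceeds $\deg_X(v)$, and that $\deg_X(v)\le K$. If its degree in the part changed, it is now at least $K+2$, so it was at least $K+1$ before. Such a vertex lies in $\sigma(X)$ at both times. Thus $\sigma(X)$ is unchanged too.

### Running the loop

A step affects at most two parts. Keep the affected parts in a work list, and test each one by inspecting its $|\mathcal D|+1$ queues. This adds $\Lambda$ time per step, which completes the proof of Proposition 8. ∎

## 6. The hierarchy: proof of Theorem 2

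Let $H_0$ consist of the edges of the graph and one singleton hyperedge $\{v\}$ for each vertex $v$. It has the same separators as the graph. Put $B=64c(k+1)$, and call each operation of Theorem 2 a *round*.

We work in *phases*. At the start of a phase, choose the least $\ell\ge1$ with $B2^\ell\ge2\operatorname{vol}(H_0)$, and set
$$M_i=B\,2^{\ell-i}\qquad(0\le i\le\ell).$$
The phase lasts $2^\ell$ rounds. For $i=0,\dots,\ell-1$ in order, start a reducer $\mathcal R_i$ on $H_i$ with parameter $M_i$, and let $H_{i+1}$ be its quotient. From then on, every change reported by $\mathcal R_i$ is passed to $\mathcal R_{i+1}$. The last hypergraph $H_\ell$ is simply stored.

Restart $\mathcal R_i$ from scratch on the current $H_i$ every $2^{\ell-i}$ rounds. Simultaneous restarts are done in increasing order of $i$. Each run of $\mathcal R_{i+1}$ is thus contained in a single run of $\mathcal R_i$.

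### The rounds

To *expose* a vertex $v$, call $\mathrm{Pin}(v)$ in $\mathcal R_0,\mathcal R_1,\dots,\mathcal R_{\ell-1}$ in order. Each call puts $v$ into the next hypergraph, so the next call is legal.

**Adding a vertex $v$.** Insert an empty hyperedge in $\mathcal R_0$. This insertion propagates through all levels. Then reveal $v$ in that hyperedge of $H_0$.

**Inserting an edge $vw$.** Expose $v$ and $w$. Then call $\mathrm{Insert}(\{v,w\})$ in $\mathcal R_0$. This propagates through all levels and is legal at each.

**Deleting an edge $vw$.** Let $e_0$ be its hyperedge in $H_0$. For $i=0,\dots,\ell-1$, call $\mathrm{Isolate}(e_i)$ in $\mathcal R_i$, and let $e_{i+1}$ be the hyperedge of $H_{i+1}$ that represents the part $\{e_i\}$. Each $e_i$ has vertex set $\{v,w\}$. Now call $\mathrm{Delete}(e_0)$, which propagates as $\mathrm{Delete}(e_1),\mathrm{Delete}(e_2),\dots$.

These deletions are legal. In $H_0$, each endpoint lies in its singleton hyperedge. If an endpoint lies in a hyperedge of $H_i$ other than $e_i$, then the part of that hyperedge gives a hyperedge of $H_{i+1}$ other than $e_{i+1}$ containing the endpoint.

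**Answering a query $(I,J)$.** Expose every vertex of $I\cup J$. Replace each hyperedge of $H_\ell$ by a clique, and compute a minimum $(I,J)$-separator by maximum flow. Apply Lemma 3 at every level. The computed set is a separator in $H_0$, and its size, truncated at $k+1$, is the correct answer.

### The size bounds hold

We claim that during any run of $\mathcal R_i$, the mass of $H_i$, counted from the start of that run, is at most $M_i$.

For $i=0$, each round adds at most $3$ to the mass. So the mass is at most $M_0/2+3\cdot2^\ell\le M_0$.

Suppose the claim holds for $i$. Each round causes at most $2k+2$ paid operations at each level. By Proposition 8(1), the mass of $H_{i+1}$ over an entire run of $\mathcal R_i$ is at most
$$\frac{M_i}4+8c(2k+2)\,2^{\ell-i}=\frac{M_i}4+\frac{M_i}4=M_{i+1}.$$
The same bound holds over any subinterval of that run, which proves the claim for $i+1$. At the last level it gives $\operatorname{vol}(H_\ell)\le B$. The flow computation in a query therefore takes $B^{O(1)}\le\Lambda$ time.

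### Running time

In one phase, level $i$ has at most $2^i$ runs. Their parameters $M_i$ sum to at most $M_0$. The level receives at most $(2k+2)2^\ell\le M_0$ paid operations.

Level $0$ receives free updates of total length at most $2^\ell$. For $i\ge1$, Proposition 8(2) bounds the total length received by level $i$ by
$$2^{i-1}M_{i-1}\Lambda=M_0\Lambda.$$
This bound does not depend on the length received by level $i-1$, so the factors $\Lambda$ do not compound across levels.

By Proposition 8(3), each level costs $M_0\Lambda$ per phase. Since $\ell=O(\log N)$, so does the whole phase. A complete phase has $M_0/B$ rounds and hence costs $\Lambda$ per round. For the last, possibly incomplete, phase we have $M_0=O(B+n_0+m_0+T)$. This proves Theorem 2. ∎

## 7. Proof of Theorem 1

### Pairwise connectivity

The separators in Theorem 2 may contain query vertices. We prevent this by duplicating vertices.

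For $U\subseteq V(G)$, form a graph $G_U$ as follows. Subdivide every edge of $G$. Then replace every $v\in U$ by a set $\hat v$ of $k+1$ nonadjacent twins, each with the neighborhood of $v$. An update of $G$ causes $O(k)$ updates of $G_U$. The subdivision vertex of a deleted edge is left isolated and is reused if that edge returns. So $N=O(n^2)$ vertex names suffice.

For distinct $s,t\in U$, let $\gamma_U(s,t)$ be the minimum size of a set that separates $s$ from $t$ in $G$ and consists of edges and of vertices outside $U$. We claim that
$$\min\{\mu_{G_U}(\hat s,\hat t),k+1\}=\min\{\gamma_U(s,t),k+1\}.\tag{3}$$
Any such set gives an $(\hat s,\hat t)$-separator of the same size in $G_U$. Conversely, a separator of size at most $k$ in $G_U$ misses at least one twin of every vertex of $U$. Its non-twin elements must therefore separate $s$ from $t$ in $G$, since any path avoiding them would lift to $G_U$ through surviving twins. This proves (3) and also shows how to recover a cut.

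For $U=V(G)$ we have $\gamma_U(s,t)=\lambda(s,t)$ by Menger's theorem. One instance of Theorem 2 thus handles edge connectivity.

For vertex connectivity, take the family $\mathcal U=\mathcal D(2,k+1)$ of Lemma 4 on the ground set $V(G)=[n]$. It has $(2k\log n)^{O(1)}$ members. Maintain $G_U$ for every $U\in\mathcal U$.

Whenever $s,t\in U$, we have $\gamma_U(s,t)\ge\kappa(s,t)$. Suppose $\kappa(s,t)\le k$. By Menger's theorem there is an $s$–$t$ vertex cut $F$ of size $\kappa(s,t)$. Apply Lemma 4 with $S=\{s,t\}$, giving weight $1$ to the vertices of $F$ and weight $0$ to all others. It yields $U\ni s,t$ that contains at most $k/(k+1)<1$ vertices of $F$, hence none. For this $U$ we have $\gamma_U(s,t)=\kappa(s,t)$.

So the minimum of (3) over all $U\in\mathcal U$ containing $s$ and $t$ is $\min\{\kappa(s,t),k+1\}$. To obtain a vertex cut from the returned cut, replace every edge other than $st$ by an endpoint outside $\{s,t\}$.

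### Global connectivity

We defer deletions, in the same way that insertions are deferred in dynamic planarity testing [8]. The argument is identical for vertex and edge connectivity.

For each $j\le k+1$, maintain a $j$-connected simple supergraph $G^+\supseteq G$ in the pairwise structure above. Call the edges of $G^+$ outside $G$ *pending*. Initially, obtain $G^+$ by joining $j$ fixed vertices to all other vertices. An edge inserted into $G$ is added to $G^+$, or ceases to be pending if it is already there. An edge deleted from $G$ becomes pending.

For an edge $vw$, the graph $G^+-vw$ is $j$-connected if and only if $v$ and $w$ are $j$-connected in it. Indeed, suppose a cut of size less than $j$ separates two vertices in $G^+-vw$. It does not separate them in $G^+$, so it must separate $v$ from $w$ in $G^+-vw$.

After initialization and after every update, try to remove pending edges one at a time using this test. At the first failure, restore that edge and stop.

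- If no pending edge remains, then $G=G^+$ is $j$-connected.
- If the test fails at $vw$, it returns a cut of size less than $j$ separating $v$ from $w$ in $G^+-vw$. This cut also separates them in $G$.

Thus we know for every $j\le k+1$ whether $G$ is $j$-connected. The cut for the least failing $j$ is a minimum cut. For each $j$, there is at most one failed test per update, and each successful test removes a pending edge. So there are $O(kn+T)$ tests for each $j$.

### Vertex failures

Apply Theorem 2 to $G$ itself, with $I=F\cup\{s\}$ and $J=F\cup\{t\}$. Every $(I,J)$-separator contains $F$. Hence $\mu(I,J)=|F|$ exactly when $F$ separates $s$ from $t$.

All these reductions stay within the time bound of Theorem 1. ∎

## 8. Open questions

Two questions remain. Can the bounds be made worst-case, as they are for insertions alone [12, 4]? And can the update time be reduced to $f(k)\log^{O(1)}n$, with an exponent independent of $k$?
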